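\documentclass{article}
\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newcommand{\FF}{\mathbb F}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\cyc}{\mathrm{cyc}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{A finite criterion for surjective adelic Galois representations}
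\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Greicius's criterion for an elliptic curve $E/K$ to have surjective adelic Galois representation imposes a condition at every prime. We show that over a totally real non-Galois cubic field, and over similar fields of every odd degree, finitely many primes suffice, independently of $E$. Outside finitely many $j$-invariants, the primes up to $19$ suffice. To prove this we answer Serre's uniformity question over these fields for all curves with irrational $j$-invariant.
\end{abstract}

\section{Introduction}
Let $E$ be an elliptic curve over a number field $K$, with discriminant $\Delta$ and $j$-invariant $j_E$. Write $\rho_{E,m}$, $\rho_{E,\ell^\infty}$ and
\[\rho_E\colon G_K\to\GL_2(\hat\ZZ)\]
for the representations of $G_K=\Gal(\overline K/K)$ on the $m$-torsion, the $\ell$-power torsion and the full torsion of $E$. Greicius \cite{Gr} found the first curve with surjective $\rho_E$. He did so by proving that $\rho_E$ is surjective exactly when
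\begin{itemize}
\item[(G1)] $\rho_{E,\ell^\infty}$ is surjective for every prime $\ell$,
\item[(G2)] $K\cap\QQ^\cyc=\QQ$, and
\item[(G3)] $\sqrt\Delta\notin K^\cyc$.
\end{itemize}
The smallest fields for which these conditions can hold are the non-Galois cubic fields.

Condition (G1) is an infinite list. Effective forms of Serre's open image theorem shorten it to a finite list, but that list grows with $E$. We show that over many fields, including all totally real non-Galois cubic fields, one finite list serves for every curve.

\subsection{Statement of results}
Call a number field \emph{real dihedral} if it is not abelian over $\QQ$ and lies in a narrow ring class field of a real quadratic field. A totally real field of odd degree $n\ge3$ whose Galois closure is dihedral of order $2n$ is real dihedral. For $n=3$ this covers every totally real non-Galois cubic field.

\begin{theorem}\label{T:crit}
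Let $K$ be a real dihedral field of odd degree. There is a constant $C_K$ such that, for every elliptic curve $E/K$, the representation $\rho_E$ is surjective if and only if
\begin{itemize}
\item[(i)] $\rho_{E,m}$ is surjective for $m=4$, $m=9$ and all primes $5\le m\le C_K$, and
\item[(ii)] $\Delta\cdot N_{K/\QQ}(\Delta)$ is not a square in $K$.
\end{itemize}
If $j_E$ lies outside a finite set depending only on $K$, then $C_K$ may be replaced by $19$.
\end{theorem}

Conditions (i) and (ii) force $j_E\notin\QQ$. So what we need is an answer to Serre's uniformity question \cite[\S4.3]{Se72} for irrational $j$-invariants.

\begin{theorem}\label{T:unif}
Let $K$ be a real dihedral field of odd degree. There is a constant $C_K$ such that $\rho_{E,p}$ is surjective for all primes $p>C_K$ and all non-CM curves $E/K$ with $j_E\notin\QQ$.
\end{theorem}

Nothing is assumed about the reduction of $E$. The main difficulty is to exclude the normalizers of Cartan subgroups, split and nonsplit. We do this over a much wider class of fields.

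\begin{theorem}\label{T:cartan}
Let $K_0$ be any real dihedral field and let $d\ge1$. There is a constant $C(K_0,d)$ with the following property. Let $E$ be a non-CM curve over a field $K$ of degree at most $d$, with $K_0\subseteq\QQ(j_E)$. Suppose that $\QQ(j_E)=K_0$, or that $E$ has no $K$-rational isogeny of prime degree. Then for $p>C(K_0,d)$ the image of $\rho_{E,p}$ does not normalize a Cartan subgroup.
\end{theorem}

\begin{corollary}\label{C:general}
Let $K$ be any number field, and suppose $\QQ(j_E)$ contains a real dihedral field $K_0$. In Greicius's criterion, \textup{(G1)} may be replaced by the following condition: $E$ has no $K$-rational isogeny of prime degree, and $\rho_{E,\ell^\infty}$ is surjective for all $\ell$ up to a bound depending only on $K_0$ and $[K:\QQ]$.
\end{corollary}

The finite criterion produces surjective curves in families.

\begin{theorem}\label{T:example}
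Let $K$ be a real dihedral field of odd degree and let $\alpha\in K\setminus\QQ$. For all but finitely many $n\in\ZZ$, every $E/K$ with $j_E=\alpha+n$ has surjective $\rho_E$.
\end{theorem}

For instance, one may take $K=\QQ(\alpha)$ with $\alpha^3-4\alpha+1=0$.

The proof of Theorem~\ref{T:cartan} runs as follows. A counterexample gives a point $P$ on a modular curve, and the heights of its Hecke components define a measure on newforms. Section~\ref{S:geom} gives a one-sided bound for the averages of Hecke eigenvalues against this measure. Section~\ref{S:anal} converts it into a two-sided bound. That bound shows that the measure charges a form $f$ with $L(f\otimes\varrho,1)\ne0$, where $\varrho$ is a dihedral representation attached to $K_0$. In Section~\ref{S:arith} we see that this contradicts a case of the Birch and Swinnerton-Dyer conjecture, which we derive from \cite{BSV}.

\begin{remark}
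One would like Theorem~\ref{T:crit} for every field satisfying (G2), with (G3) in place of (ii). We do not prove this. In particular we do not reach the complex cubic fields, such as the field of Greicius's example, because there the relevant $L$-functions have root number $-1$. Our constant $C_K$ is ineffective.
\end{remark}

\subsection{Related results}
Zywina \cite{Zy10} proved that almost all curves over a field $K\neq\QQ$ satisfying (G2) have surjective $\rho_E$. Corwin, Feng, Li and Trebat-Leder \cite{CFLT} extended Greicius's tests for individual curves to other cubic fields and to non-semistable curves. Zywina \cite{Zy24} describes the adelic image for all but finitely many $j_E\in K$, assuming that the mod $\ell$ image contains $\SL_2(\FF_\ell)$ for $\ell>19$. Theorem~\ref{T:unif} and Faltings's theorem remove that assumption for our fields when $j_E\notin\QQ$.

Over $\QQ$, the Borel and split Cartan cases of Serre's question are due to Mazur \cite{Ma78} and to Bilu and Parent \cite{BP}. Le Fourn \cite{LF} treated $\QQ$-curves over imaginary quadratic fields. Larson and Vaintrob \cite{LV}, following Momose, studied the Borel case over general fields; their uniform bound needs GRH. Turcas \cite{Tu} deduces uniformity over all number fields from the Bombieri--Lang conjecture. He also reports \cite[\S1.4]{Tu} an announcement by Alp\"oge, in December 2026, of that conjecture and of an explicit uniform bound. The announced bound would imply Theorems~\ref{T:unif} and~\ref{T:cartan}. The announcement omits the proofs, and we make no use of it.

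Several of our ideas have familiar sources. Rank zero quotients come from Mazur's work, and the use of isogeny estimates from \cite{BP}. Inequality \eqref{E:mumford} is a form of Mumford's gap principle \cite{Mu}, which Parent \cite{Pa} has applied on $X_0(p)$. The logarithmic saving in Section~\ref{S:anal} is in the spirit of Holowinsky's sieve \cite{Ho}. The passage from ring class characters to triple products is due to Darmon and Rotger \cite{DR}.

\subsection{Notation and conventions}\label{SS:not}
Throughout, $p$ is a large prime and $N=p^2$. We write $e(z)=e^{2\pi iz}$, and $\tau(n)$ and $\sigma(n)$ for the number and the sum of the divisors of $n$. Implied constants may depend on $K_0$ and $d$ but never on $p$ or $E$, and $o(1)$ refers to $p\to\infty$.

The symbol $\int\cdots dv$ denotes the sum over the places $v$ of a sufficiently large number field $k$, with weights $[k_v:\QQ_v]/[k:\QQ]$. Thus the Weil height is $h(j)=\int\log^+|j|_v\,dv$. If $E$ and $E'$ are linked by an isogeny of degree $n$, comparison with the Faltings height gives
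\begin{equation}\label{E:isog}
h(j_{E'})\ll h(j_E)+\log 2n.
\end{equation}

Suppose $p$ is large in terms of $[K:\QQ]$. Then the projective image of $\rho_{E,p}$ is not $A_4$, $S_4$ or $A_5$ \cite[p.~36]{Ma77}. So the image contains $\SL_2(\FF_p)$, lies in a Borel subgroup, or normalizes a Cartan subgroup. The last case holds whenever its order is prime to $p$ \cite[\S2]{Se72}.

\section{Some (Arakelov) geometry}\label{S:geom}

\subsection{Green functions}
Let $X(p)$ be the connected modular curve of full level $p$ over $\Qbar$. It is a Galois cover of the $j$-line with group $G=\PSL_2(\FF_p)$. Points are noncuspidal unless we say otherwise, and $h(x)=h(j(x))$. On $X(p)$ and its quotients we identify a point $x$ with the class of $x-\xi$ in $\mathrm{Jac}(\Qbar)\otimes\RR$, where $\xi$ is any fibre of $j$ scaled to degree one. The N\'eron--Tate pairing and norm are written $\ip{\ }{\ }$ and $\|\ \|$. Note that $\sum_{\gamma\in G}\gamma x=0$.

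For a finite place $v$, let $\mu_v$ be the uniform probability measure on the points of the Berkovich curve of $X(p)$ above the Gauss point of the $j$-line. Let $g_v(x,y)$ be its Green function \cite{Th,Zh}. This function is symmetric, has a singularity $-\log|x-y|_v$, and has mean zero for $\mu_v$. It is superharmonic in $x$ off the support of $\mu_v$. Put $\lambda_v(x)=\log^+|j(x)|_v$.

For an infinite place $v$, let $K_s$ be the heat kernel of $\Gamma(p)\backslash\mathbb H$, a surface of area $V=\pi|G|/3$, and put
\[g_v(x,y)=2\pi\int_0^\infty\bigl(K_s(x,y)-1/V\bigr)\,ds.\]
Let $z$ be the point of the standard fundamental domain with $j(z)=j(x)$. Put $Y(x)=\operatorname{Im}z$ and $\lambda_v(x)=-\log|\eta(z)^{24}Y(x)^6|+c_0$. For a suitable absolute constant $c_0$ we have, at every place,
\[\sum_{\gamma\in G}g_v(x,\gamma y)=-\log|j(x)-j(y)|_v+\lambda_v(x)+\lambda_v(y),\]
because both sides are the Green function of the $j$-line.

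Set $(x\cdot y)=\int g_v(x,y)\,dv$ and $h^*(x)=\int\lambda_v(x)\,dv$. By concavity of the logarithm, $h^*(x)=h(x)+O(\log(2+h(x)))$. The $g_v$ compute N\'eron's local symbols on divisors of degree zero \cite{Gs}. Applying this to $x-\xi$ and $y-\xi'$, for two general fibres, gives
\begin{equation}\label{E:pair}
\ip xy=\frac{h^*(x)+h^*(y)}{|G|}-(x\cdot y)\qquad(x\ne y).
\end{equation}

\begin{lemma}\label{L:lower}
We have $g_v(x,y)\ge-c_v$, where $c_v=0$ for $v\nmid p\infty$, $c_v\ll|G|^{-1}\log p$ for $v\mid p$, and $c_v\ll|G|^{-1}\log(pY(x)Y(y))$ for $v\mid\infty$.
\end{lemma}
\begin{proof}
At a finite place, $g_v$ takes its minimum with both arguments in the support of $\mu_v$. For $v\nmid p$ the support is a single point, by good reduction, so the minimum is $0$.

For $v\mid p$ the support consists of the $p+1$ points $\zeta_C$ given by the Igusa components \cite[13.7]{KM}. They are indexed by the canonical subgroup $C\in\mathbb P^1(\FF_p)$. Since $G$ permutes them doubly transitively, there is a number $a$ with $g_v(\zeta_C,\zeta_{C'})=-a$ for $C\ne C'$ and $g_v(\zeta_C,\zeta_C)=pa$.

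To find $a$, use the modular unit $U_C=\Delta(E/C,\omega')/\Delta(E,\omega)$, where $\omega'$ pulls back to $\omega$. On the Tate curve it equals $p^{12}\Delta(q^p)/\Delta(q)$ if $C=\mu_p$, and $\Delta(q^{1/p})/\Delta(q)$ for some $p$-th root of $q$ otherwise. So $U_C/U_{C'}$ has absolute value $p^{-12}$ at $\zeta_C$ and $p^{12}$ at $\zeta_{C'}$. Its divisor is $(p^2-1)(D_C-D_{C'})$, where $D_C$ consists of $(p-1)/2$ cusps, lying in open discs with boundary $\zeta_C$. As $\log|U|_v+g_v(\cdot,\operatorname{div}U)$ is constant for any function $U$, we get
\[24\log p=2(p^2-1)\tfrac{p-1}2(p+1)a.\]
Thus $a=24(p^2-1)^{-2}\log p$.

For $v\mid\infty$, Selberg's spectral gap $3/16$ gives
\[|K_s(x,y)-1/V|\le e^{-3(s-1)/16}\bigl(K_1(x,x)K_1(y,y)\bigr)^{1/2}\qquad(s\ge1).\]
Comparison with $\SL_2(\ZZ)$ gives $K_1(x,x)\ll Y(x)$. Use $K_s\ge0$ up to a large multiple of $\log(pY(x)Y(y))$, and the displayed bound from there on.
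\end{proof}

Near cusps and elliptic points we can do better. Consider the families
\[E_t\colon y^2=x^3+x+t\qquad\text{and}\qquad E_t\colon y^2=x^3+tx+1,\]
for which $j-1728=-6^6t^2/(4+27t^2)$ and $j=6912t^3/(4t^3+27)$ respectively. An elliptic point $e\in X(p)$ is a level structure on one of the curves $E_0$. It extends formally to a level structure $\varphi_e(t)$ on $E_t$. Then $t$ is a formal parameter at $e$, and the stabilizer $G_e$, of order $2$ or $3$, multiplies $t$ by roots of unity.

\begin{lemma}\label{L:discs}
\begin{itemize}
\item[(i)] There are radii $r_v\le1$, equal to $1$ for $v\nmid6p\infty$ and with $\int\log(1/r_v)\,dv\ll\log p$, such that $\varphi_e$ converges for $|t|_v<r_v$. On this disc
\[g_v(\varphi_e(t),\varphi_e(t'))\ge\log(r_v/|t-t'|_v)-c_v',\qquad\text{where } c'_v\geq 0\text{ and }\textstyle\int c'_v\,dv\ll1.\]
\item[(ii)] For each $x$ there are subgroups $U_v\subset G$ of order $p$ such that
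\[\int\sum_{1\ne\gamma\in U_v}g_v(x,\gamma x)\,dv\ge(1-1/p)h(x)-O\bigl(\log p+\log(2+h(x))\bigr).\]
\end{itemize}
\end{lemma}
\begin{proof}
(i) Let $v$ be finite. For $|t|_v<|6|_v^{c}$, with $c$ absolute, the family has a smooth model whose reduction does not depend on $t$. If $v\nmid p$, the $p$-torsion is \'etale and its points extend over this disc. If $v\mid p$, extend $R_0\in E_0[p]$ to any integral section $R(t)$. Then $pR(t)$ lies in the formal group, with parameter of size at most $|t|_v$. For $|t|_v<|p|_v^2$, the formal logarithm and exponential divide it by $p$. Subtracting the quotient from $R(t)$ gives a torsion section through $R_0$. So we may take $r_v=|6^cp^2|_v$.

The image of the disc misses the support of $\mu_v$. Hence $g_v(\varphi_e(t),\varphi_e(t'))+\log|t-t'|_v$ is superharmonic in $t$. The inequality follows from Lemma~\ref{L:lower} and the minimum principle.

For $v\mid\infty$ take $r_v$ small and absolute, so that $t$ is a coordinate on a fixed disc in $\mathbb H$. In the proof of Lemma~\ref{L:lower}, bound $K_s$ below by the heat kernel of $\mathbb H$ for $s\le1$. This gains $-\log|t-t'|-O(1)$.

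(ii) Let $v$ be finite with $|j(x)|_v>1$. Then $x$ lies in a Tate disc $|t|_v<1$, where $t^p=q$. Let $U_v$ be the stabilizer of its cusp, which multiplies $t$ by $p$-th roots of unity. The minimum principle gives $g_v(x,\gamma x)\ge\frac1p\log|j(x)|_v-c_v$ for $1\neq\gamma\in U_v$.

Let $v$ be infinite with $Y(x)>1$. Identify the cuspidal neighbourhood $\operatorname{Im}z>1$ containing $x$ with the unit disc. Then $x$ has a coordinate $t$ with $|t|=e^{-2\pi(Y(x)-1)/p}$. The function
\[y\mapsto g_v(x,y)+\frac{2\pi}V\log Y(y)-\log\left|\frac{1-\bar t\,t(y)}{t-t(y)}\right|\]
is harmonic on the disc. (It is square integrable at the cusp, so it extends there.) On the boundary it is at least $-c_v$. Sum over $t(y)=\zeta t$ with $\zeta^p=1$, $\zeta\ne1$, using $\prod|1-\zeta|=p$ and $\prod\bigl|1-\zeta|t|^2\bigr|\ge1$. This gives the lower bound $(1-1/p)2\pi Y(x)-O(\log (pY(x)))$.

At the remaining places choose any $U_v$ and apply Lemma~\ref{L:lower}.
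\end{proof}

Formula \eqref{E:pair} also holds for $x=y=e$ if $g_v(e,e)$ is read as $\lim_{t\to0}(g_v(\varphi_e(t),e)+\log|t|_v)$ \cite[\S5]{Gs}. So part (i) gives
\begin{equation}\label{E:ell}
\|e\|^2\ll\log p\quad\text{for every elliptic point }e.
\end{equation}

\subsection{Points of bounded degree}
Let $X/\QQ$ be the modular curve of the normalizer of a split or nonsplit Cartan subgroup, and let $J$ be its Jacobian. Over $\Qbar$ we have $X=X(p)/H$. Here $H\subset G$ is dihedral of order $p\pm1$, and the Cartan subgroup gives a cyclic subgroup $T$ of index two. If $x,y$ lie above $P,Q\in X$, then $\ip PQ=\sum_{\gamma\in H}\ip x{\gamma y}$. By \eqref{E:pair} and Lemma~\ref{L:lower}, there is an absolute constant $C$ with
\begin{equation}\label{E:mumford}
\ip PQ\le C\,\frac{h(P)+h(Q)+\log p}{N}\qquad(P\ne Q).
\end{equation}

For the rest of this section, $E/K$ is a non-CM curve with $[K:\QQ]\le d$ whose mod $p$ image normalizes a Cartan subgroup. Let $P\in X(K)$ be the resulting point and $x\in X(p)$ a point above it. Put
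\[h=h(j_E),\qquad u=\|P\|^2.\]
Le Fourn \cite[Th.~5.2]{LF}, using the period theorem of Gaudron and R\'emond, bounds $p$ linearly in the Faltings height of $E$; see also \cite{Fu}. For large $p$ this says
\begin{equation}\label{E:GR}
h\gg p.
\end{equation}

\begin{lemma}\label{L:nonint}
If $j_E$ is not an algebraic integer, then $h\gg p\log p$.
\end{lemma}
\begin{proof}
Let $v$ be a place of $K$, of norm $N_v$, with $v(j_E)<0$. The mod $p$ image has order prime to $p$, so the theory of the Tate curve gives $p\mid v(j_E)$. This suffices if $N_v\ge p-1$. Otherwise Frobenius at $v$ has eigenvalues $\pm(1,N_v)$ on $E[p]$, which are distinct and have nonzero sum. So the Cartan subgroup is split and $\mu_p$ is one of its axes. Then $E/\mu_p$ is defined over a field of degree at most $2d$, and its $j$-invariant has valuation at most $-p^2$. Now \eqref{E:isog} gives $h\gg p^2$.
\end{proof}

\begin{proposition}\label{P:height}
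For large $p$ we have $u\gg h$.
\end{proposition}
\begin{proof}
Suppose instead that $u=o(h)$ along a sequence of examples.

\smallskip\noindent\emph{Step 1: counting ramification.}
If $x=\varphi_e(t)$ at $v$ with $|t|_v<r_v$, put $e_v=e$ and $\delta_v=\log(r_v/|t|_v)$. We may assume the radii small enough that this does not happen over both $0$ and $1728$. The numbers $1/j_E$ and $1/(j_E-1728)$ have height $h+O(1)$. The formulas for $j(E_t)$ therefore give
\[\int_{j(e_v)=1728}\delta_v\,dv=\frac h2+O(\log p),\qquad\int_{j(e_v)=0}\delta_v\,dv=\frac h3+O(\log p).\]
Let $Z_1$ be the set of elliptic points $e$ with $G_e\subseteq T$. Let $Z_2$ be the set of those for which $G_e$ is generated by an involution in $H\setminus T$. Put $A_i=\int_{e_v\in Z_i}\delta_v\,dv$. By \eqref{E:pair},
\[u=-\sum_{\gamma\notin H}\ip x{\gamma x}\ge\sum_{\gamma\notin H}(x\cdot\gamma x)-2h^*(x).\]
At each $v$, apply Lemma~\ref{L:discs} to the $\gamma\notin H$ lying in $U_v$ or $G_{e_v}$, and Lemma~\ref{L:lower} to the others. Since $U_v\cap H=1$ and $1+\frac12+\frac23-2=\frac16$, we obtain
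\begin{equation}\label{E:RH}
u\ge h/6-2A_1-A_2-o(h).
\end{equation}

\smallskip\noindent\emph{Step 2: Cauchy--Schwarz.}
Let $D_i$ be the image of $Z_i$ in $X$, as a reduced divisor, and let $k_i$ be its degree. An element of $G$ of order $2$ or $3$ has $O(p)$ fixed points, so $k_1\ll1$ and $k_2\ll p$. By \eqref{E:ell}, \eqref{E:pair} and Lemma~\ref{L:lower}, we have $\|D_i\|^2\ll k_i\log p$. By \eqref{E:pair} and Lemmas~\ref{L:lower} and~\ref{L:discs}(i),
\[A_i\le-\ip P{D_i}+o(h)\ll(k_iu\log p)^{1/2}+o(h).\]
Thus $A_1=o(h)$. If $j_E$ is not integral, Lemma~\ref{L:nonint} gives $A_2=o(h)$ as well, contradicting \eqref{E:RH}. So assume $j_E$ is integral. It is enough to prove $A_2\le h/8+o(h)$.

\smallskip\noindent\emph{Step 3: a function vanishing on $Z_2$.}
Choose an infinite place where $|j_E|$ is largest. Uniformize $X(p)$ there so that $x$ is represented by a point $z_0$ of the standard fundamental domain. Then $\operatorname{Im}z_0\gg h\gg p$.

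We use Klein's theta constants. Put $(M,\kappa)=(24,(\frac{12}\cdot))$ if $p\equiv1\pmod4$, and $(M,\kappa)=(8,(\frac{-4}\cdot))$ otherwise. For $a\in\FF_p$ let
\[\theta_a(z)=\eta(z)^{-1}\sum_{m\equiv a\ (p)}\kappa(m)\,e(m^2z/Mp).\]
Write $\overline M$ for the inverse of $M$ mod $p$. Direct substitution and Poisson summation give
\[\theta_a(z+1)=e\Bigl(\frac pM-\frac1{24}\Bigr)e\Bigl(\frac{\overline Ma^2}p\Bigr)\theta_a(z),\qquad
\theta_a(-1/z)=\frac{\epsilon}{\sqrt p}\sum_be\Bigl(\frac{-2\overline Mab}p\Bigr)\theta_b(z),\]
with $\epsilon^4=1$. Up to scalars, these are the formulas of the Weil representation of $\SL_2(\FF_p)$. Hence $\theta_a\circ\gamma=\nu_0(\gamma)\theta_a^\gamma$ for $\gamma\in\SL_2(\ZZ)$, where $\theta\mapsto\theta^\gamma$ is the Weil action and $\nu_0$ is the character with value $e(p/M-1/24)$ on $z\mapsto z+1$. By the choice of $M$, the character $\nu=\nu_0^3$ has order at most two. In particular $\nu_0(-1)=1$, so the Weil action factors through $G$.

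If $\gamma$ is upper triangular with diagonal entry $c$, then $\theta_1^\gamma$ is a root of unity times $\theta_{c^{\pm1}}$. Otherwise $\theta_1^\gamma=p^{-1/2}\sum_b\zeta_b\theta_b$, with roots of unity $\zeta_b$.

The character $\nu$ takes a single value $\nu_2$ on the elements of order four. Let $\chi$ be the character of $H/T$ with value $-\nu_2$ outside $T$, and put
\[\Phi=\sum_{\gamma\in H}\chi(\gamma)(\theta_1^\gamma)^3.\]
If $\gamma\in\SL_2(\ZZ)$ has order four and maps into $H\setminus T$, then $\Phi\circ\gamma=-\Phi$. So $\Psi=\Phi^2$ is a function on $X(p)$, regular away from the cusps, which vanishes to order at least two on $Z_2$.

The formulas above give the expansion of $\Psi$ at every cusp. They show that $\Psi$ is defined over $\Qbar$ and that $p^3\Psi$ is integral over $\ZZ[j]$. Bounding the conjugate expansions term by term gives $|\Psi|_v\le p^{O(1)}\max(1,|j|_v)^{1/4}$ at every infinite place. The exponent comes from $\eta^{-6}$. When $e_v\in Z_2$, the Schwarz lemma for $\Psi\circ\varphi_{e_v}$ improves the bound on $|\Psi(x)|_v$ by a factor $e^{-2\delta_v}$. If $\Psi(x)\ne0$, the product formula now gives $2A_2\le h/4+O(\log p)$, as required.

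\smallskip\noindent\emph{Step 4: $\Phi(z_0)\ne0$.}
No nontrivial element of $T$ is upper triangular. Otherwise the Cartan subgroup would be split with axis $\langle1/p\rangle$. Then $j(pz_0)$ would have degree at most $2d$, and so height $\gg ph$, contrary to \eqref{E:isog}. Hence $H$ has at most one nontrivial upper triangular element, and its diagonal entry satisfies $c^2=-1$.

Put $s=\exp(-2\pi\operatorname{Im}z_0/Mp)$, which is bounded away from $1$. For $\gamma=1$ we have $|\eta\theta_1^\gamma(z_0)|=(1+o(1))s$. For the other upper triangular element this quantity is $o(s)$, since its series involves only $m^2\ge p-1$. For all remaining $\gamma$ it is $O(p^{-1/2}s)$. As $|H|\le p+1$, we get $|\eta^3\Phi(z_0)|=(1+o(1))s^3$.
\end{proof}

\subsection{Hecke correspondences}
Let $w$ be the Fricke involution of level $N$. In the split case $X=X_0(N)/w$. In the nonsplit case $J$ is isogenous over $\QQ$ to the new part of the Jacobian of $X_0(N)/w$, compatibly with the $T_n$ for $p\nmid n$ \cite{Ch,dSE}. These $T_n$ are self-adjoint for the height pairing. So each $\mathbf v\in J(\Qbar)\otimes\RR$ is an orthogonal sum of eigenvectors $\mathbf v_f$, indexed by weight two newforms $f$ of two kinds.
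\begin{itemize}
\item The \emph{new} $f$ have level $N$ and $f|w=f$. Put $f^+=f$.
\item The \emph{old} $f$ have level $p$ and occur only in the split case. Put $f^+=f+f|w=f(z)-a_p(f)pf(pz)$.
\end{itemize}

For $p\nmid n$ let $t_n$ be the correspondence $T_n$ on $X$. For $p\mid n$ put $t_n=0$ in the nonsplit case, and $t_n=\varpi_*T_n\varpi^*$ in the split case, where $\varpi\colon X_0(N)\to X$ is the quotient map. Then
\[t_n\mathbf v_f=a_n(f^+)\mathbf v_f\qquad\text{for all }n\geq1.\]
Indeed, for $p\mid n$ the operator $T_n$ kills the new forms. For old $f$ it sends $f^+$ to $a_n(f^+)f$, which $1+w$ sends to $a_n(f^+)f^+$.

Each $t_n$ is effective of degree at most $2\sigma(n)$. By the Manin--Drinfeld theorem, the vector $t_nQ$ is the sum of the points of the divisor $t_nQ$. The curves underlying these points are linked to that of $Q$ by isogenies of degree $n$ or $np^2$.

\begin{definition}
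A form $\sum b(n)e(nz)\in S_2(\Gamma_0(N))$ is \emph{admissible} if it is fixed by $w$, has real coefficients, and for some squarefree $m$ satisfies
\[b(n)\le\beta(n):=\mathbf 1_m(n)+\frac{\sigma(n)}N\Bigl(1+\frac nN\Bigr)\qquad(n\ge1).\]
Here $\mathbf 1_m$ is the indicator function of the numbers $mk^2$.
\end{definition}

If $p\nmid k$, then $T_k$ sends an admissible form to $O_k(1)$ times an admissible form. This is clear from the formula $\sum_{c\mid(k,n)}c\,b(kn/c^2)$ for its coefficients.

\begin{lemma}\label{L:hecke}
Let $Q$ be a conjugate of $P$ over $\QQ$, possibly equal to $P$.
\begin{itemize}
\item[(i)] The series $\sum_n\ip P{t_nQ}e(nz)$ is $O(u)$ times an admissible form.
\item[(ii)] If the curves underlying $P$ and $Q$ are not isogenous over $\Qbar$, then $|\ip PQ|\ll u/\sqrt p$.
\item[(iii)] We have $\sum_{f\ \mathrm{old}}\|P_f\|^2\ll u/p$.
\end{itemize}
\end{lemma}
\begin{proof}
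(i) The series equals $\sum_f\ip{P_f}{Q_f}f^+$. The homomorphisms between the two curves form a group of rank at most one. So $P$ occurs in $t_nQ$ at most four times, and only for $n$ in one square class. Each occurrence contributes $u$. Every other point contributes at most $O(u(1+n/N)/N)$, by \eqref{E:mumford}, \eqref{E:isog}, \eqref{E:GR} and Proposition~\ref{P:height}.

(ii) The upper bound for $\ip PQ$ follows from \eqref{E:mumford}. A weight two form fixed by $w$ vanishes at $i/p$. The point $P$ occurs in no $t_nQ$, while $Q$ occurs in $t_{k^2}Q$ for $k^2<p$. Hence
\[0=\sum_n\ip P{t_nQ}e^{-2\pi n/p}\le\ip PQ\sum_{k^2<p}e^{-2\pi k^2/p}+O(u).\]
The last sum is $\gg\sqrt p$, which gives the lower bound.

(iii) Let $\mathbf y=\sum_{\gamma\in H}\gamma x$ be the pullback of $P$, and put $k(\gamma)=\ip{\mathbf y}{\gamma \mathbf y}/|H|$. Then $k=u$ on $H$, and $k\le O(u|H|/|G|)$ off $H$. Since $\sum_Gk(\gamma)=0$, it follows that $\sum_G|k(\gamma)|\ll pu$. The old part of $J$ comes from $X_0(p)$, so it pulls back into the isotypic part of the Steinberg representation of $G$. The Steinberg character $\mathrm{St}$ equals $p$ at the identity and lies in $\{0,\pm1\}$ elsewhere. Therefore
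\[\sum_{f\ \mathrm{old}}\|P_f\|^2\le\frac p{|G|}\sum_{\gamma\in G}\mathrm{St}(\gamma)k(\gamma)\ll\frac up.\qedhere\]
\end{proof}

\section{Some analysis}\label{S:anal}
Fix an irreducible Artin representation $\varrho$ induced from a character of a quadratic field. Write $L(\varrho,s)=\sum a(n)n^{-s}$, so that $|a(n)|\le\tau(n)$. The character of $\varrho$ has mean square one and vanishes on half of the group. Its mean absolute value is therefore at most $1/\sqrt2<3/4$. Chebotarev's theorem gives
\begin{equation}\label{E:lac}
\mathfrak S(z):=\exp\sum_{q\le z}\frac{|a(q)|-1}q\ll(\log z)^{-1/4}.
\end{equation}
From now on $q$ denotes a prime. In this section $X$ denotes a positive real number and $d$ a divisor.

\begin{proposition}\label{P:anal}
Let $\mathcal F=\sum b(n)e(nz)$ be admissible. For $X\ge1$ and $A\ge1$ we have
\begin{align}
\sum_{n\le X}|b(n)|&\ll X^{1/2}+X(X/N)^{1/2}(1+X/N)^{3/2},\label{E:l1}\\
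\sum_{n>A}\frac{|a(n)b(n)|}{n(1+n/N)^{10}}&\ll A^{-1/4}+(\log p)^{-1/8}.\label{E:tail}
\end{align}
\end{proposition}
\begin{proof}
Put $W_X(n)=e^{-2\pi n/X}$, let $r_c(n)$ be the Ramanujan sum, and set
\[S(c,X)=\sum_nb(n)r_c(n)W_X(n)=\sum_{a\in(\ZZ/c)^\times}\mathcal F(a/c+i/X).\]
Let $p\nmid c$, and choose $a'$ with $Naa'\equiv-1\pmod c$. There is an Atkin--Lehner matrix $\left(\begin{smallmatrix}Na'&*\\Nc&-Na\end{smallmatrix}\right)$ of determinant $N$. It fixes $\mathcal F$ and sends $a/c+i/X$ to $a'/c+iX/Nc^2$. Thus
\begin{equation}\label{E:vor}
S(c,X)=-\frac{X^2}{Nc^2}\,S(c,Nc^2/X).
\end{equation}
We have $|b|\le2\beta-b$, and $\sum\beta W_X\ll X^{1/2}+X^2/N+X^3/N^2$ for all $X>0$. Taking $c=1$ gives
\[\sum|b|W_X\le2\sum\beta W_X+\frac{X^2}N\sum\beta W_{N/X},\]
which proves \eqref{E:l1}.

The bound \eqref{E:l1} and the divisor bound handle the terms of \eqref{E:tail} with $n\le N^{9/10}$ or $n\ge N^{11/10}$. Put $\mathcal L=\log N$. By dyadic summation it remains to prove that, for $N^{9/10}\le X\le N^{11/10}$,
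\begin{equation}\label{E:goal}
\sum_{n\le X}|a(n)b(n)|\ll\mathcal M\mathcal L^{-1/8},\qquad\text{where }\mathcal M=X(X/N)^{1/3}(1+X/N)^2.
\end{equation}
Write $W=W_X$ and $R=N^{1/10}$. In sums weighted by $W$, the terms with $n>N^2$ are negligible.

\smallskip\noindent\emph{Step 1: sums over multiples.}
By \eqref{E:l1} we have $\sum|b|\tau W_Y\ll Y^{2/3}$ for $0<Y\le p$. Also $\sum_{c\le2C}|r_c(n)|\le2C\tau(n)$. So for $1\le C\le R$, formula \eqref{E:vor} gives
\[\sum_{C\le c<2C}\frac{|S(c,X)|}{\sqrt c}\ll\frac{X^2}{NC^{3/2}}\Bigl(\frac{NC^2}X\Bigr)^{2/3}\le\mathcal MC^{-1/6}.\]
Summing over dyadic $C$, and using orthogonality of characters, we have
\begin{equation}\label{E:type1}
\sum_{c\le R}\frac{|S(c,X)|}{\sqrt c}\ll\mathcal M,\qquad\sum_{d\mid n}b(n)W(n)=\frac1d\sum_{c\mid d}S(c,X).
\end{equation}
The definition of $\beta$ gives $\sum_{d\mid n}\beta(n)W(n)\ll\mathcal M\tau(d)/d$ for $d\le R$.

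\smallskip\noindent\emph{Step 2: a short divisor sum.}
Put $z=N^{20/\log\mathcal L}$, and call a number smooth if its prime factors are at most $z$. Let $n_1$ be the largest smooth divisor of $n$, and put $\alpha(n)=|a(n_1)|$. For $n\le N^2$ the number $n/n_1$ has at most $(\log\mathcal L)/10$ prime factors, so
\begin{equation}\label{E:rough}
|a(n)|\le\mathcal L^{1/10}\alpha(n).
\end{equation}
Write $\alpha=1*\alpha'$. Then $\alpha'$ is multiplicative, supported on smooth numbers, and bounded by $\tau$. Let $\mathcal D$ be the set of smooth numbers in $(R^{1/3},R]$. For $n\le N^2$,
\begin{equation}\label{E:trunc}
\alpha(n)=\sum_{d\mid n,\ d\le R}\alpha'(d)+O\Bigl(\sum_{d\mid n,\ d\in\mathcal D}\tau(d)^{120}\Bigr).
\end{equation}
Indeed, there is no error if $n_1\le R$. Otherwise the error is at most $\tau(n_1)^2$. In that case $n_1$ is a product of at most $60$ elements of $\mathcal D$, because $z\le R^{1/3}$.

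We need two estimates, uniform in $c$:
\begin{equation}\label{E:euler}
\sum_{c\mid d}\frac{\alpha'(d)}d\ll\frac{\mathfrak S(z)}{\sqrt c},\qquad
\sum_{\substack{c\mid d,\ d>R^{1/3}\\d\text{ smooth}}}\frac{\tau(d)^{121}}d\ll\frac1{\mathcal L\sqrt c}.
\end{equation}
The first follows from the Euler product, whose factor at a prime $q\le z$ not dividing $c$ is $1+(|a(q)|-1)/q+O(q^{-2})$. For the second, insert the factor $(d/R^{1/3})^{B/\log z}$ with $B$ fixed, and drop the lower bound on $d$. The Euler product then gives $O_B(c^{-1/2}\mathcal L^{2^{121}-B/600})$, and we take $B$ large.

\smallskip\noindent\emph{Step 3: conclusion.}
We have $\sum|b|\alpha W\le2\sum\beta\alpha W-\sum b\alpha W$. The standard upper bound for nonnegative multiplicative functions \cite[Th.~01]{HT} gives $\sum_{n\le Y}\alpha(n)\sigma(n)/n\ll Y\mathfrak S(z)$ for $Y\ge z$. The term $\mathbf 1_m$ contributes $O(X^{2/3})$. So $\sum\beta\alpha W\ll\mathcal M(\mathfrak S(z)+1/\mathcal L)$.

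Insert \eqref{E:trunc} into $\sum b\alpha W$. By \eqref{E:type1} and \eqref{E:euler}, the main term is
\[\sum_{c\le R}S(c,X)\sum_{c\mid d,\ d\le R}\frac{\alpha'(d)}d\ll\mathcal M\bigl(\mathfrak S(z)+1/\mathcal L\bigr).\]
Using $|b|\le2\beta-b$ again, the error term is
\[\ll\sum_{d\in\mathcal D}\frac{\tau(d)^{120}}d\Bigl(\mathcal M\tau(d)+\sum_{c\mid d}|S(c,X)|\Bigr)\ll\mathcal M/\mathcal L.\]
Now \eqref{E:lac} and \eqref{E:rough} give \eqref{E:goal}.
\end{proof}

\section{Some arithmetic}\label{S:arith}
Fix a real quadratic field $F$ with character $\chi_F$, and a narrow ring class field $L$ of $F$. The group $\Gamma=\Gal(L/\QQ)$ is generalized dihedral. Its irreducible representations of dimension greater than one have the form $\varrho=\Ind_F^\QQ\psi$, with $\psi$ a ring class character, and they are real. A ring class character has the same sign at both real places; we call this its sign. We take $p$ large enough to be unramified in $L$.

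\subsection{Ring class twists}
Our goal here is the following case of the Birch and Swinnerton-Dyer conjecture.

\begin{proposition}\label{P:bsd}
Let $p$ be large in terms of $L$. Let $f$ be a newform of weight two and level $N$ with $f|w=f$, with coefficient field $K_f$ and abelian variety $A_f$. If $L(f\otimes\varrho,1)\ne0$, then $\varrho$ does not occur in $A_f(L)\otimes_{K_f}\Qbar$.
\end{proposition}

Darmon and Rotger \cite{DR} prove such a statement for elliptic curves, given a nonvanishing auxiliary twist. We follow their reduction, using the next theorem.

\begin{theorem}[{Bertolini--Seveso--Venerucci \cite[Th.~B]{BSV}}]\label{T:BSV}
Let $f$ be a newform of weight two and trivial character. Let $g_1,g_2$ be cuspidal newforms of weight one, with inverse characters and levels prime to that of $f$. Let $r\ge5$ be a prime dividing none of the levels, and fix $\Qbar\hookrightarrow\Qbar_r$. Suppose that $a_r(f)$ is an $r$-adic unit and that the $r$-th Hecke polynomials of $g_1$ and $g_2$ are separable. If $L(f\otimes g_1\otimes g_2,1)\ne0$, then every class in the Bloch--Kato Selmer group of the self-dual $r$-adic representation of $f\otimes g_1\otimes g_2$ has trivial restriction at $r$.
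\end{theorem}

The auxiliary twist comes from a closed geodesic; compare \cite{AY}. We find one by averaging modular symbols, in the manner of \cite{LR}.

\begin{lemma}\label{L:twist}
Let $p$ and $f$ be as in Proposition~\ref{P:bsd}. For each sign there is a ring class character $\psi'$ of $F$ of that sign, unramified at $p$, with $L(f\otimes\Ind\psi',1)\ne0$.
\end{lemma}
\begin{proof}
In this proof implied constants may depend on $f$ and $p$. Fix a unit $\varepsilon>1$ of $F$ of norm one. Its trace $t_0$ is not $\pm2$ mod $p$, as $p$ is large. Put $\gamma_0=\left(\begin{smallmatrix}t_0&-1\\1&0\end{smallmatrix}\right)$. Then $C=\FF_p[\gamma_0]^\times$ is a Cartan subgroup. Let $\Gamma_C$ be its preimage in $\SL_2(\ZZ)$.

The form $f$ occurs on both Cartan curves. So its automorphic representation contains a holomorphic weight two vector $\phi\neq0$ fixed by the preimage of $C$ in $\GL_2(\hat\ZZ)$. Put $\phi^\pm(g)=\phi(g)\pm\phi(g\operatorname{diag}(-1,1)_\infty)$. This vector defines a harmonic differential $d\Omega$ on $\Gamma_C\backslash\mathbb H$, where
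\[\Omega(z)=\sum_{n\ge1}\bigl(b_ne(nz/p)+b_n'e(-n\bar z/p)\bigr).\]
Some $b_{n_0}$ is nonzero, and Deligne's bound gives $b_n,b_n'\ll n^{-1/2+\epsilon}$ for any $\epsilon>0$. The period of $\gamma\in\Gamma_C$ is $\Omega(\gamma z)-\Omega(z)$, which does not depend on $z$.

Choose a prime $\ell\equiv1\pmod p$ that splits in $F$, and embed $F$ in $\QQ_\ell$. Consider the powers $\varepsilon^n$, $n\geq1$, that are congruent to $\varepsilon$ mod $p$. Their closure in $\ZZ_\ell^\times$ contains $\varepsilon+\ell^{k_0}\ZZ_\ell$ for some $k_0\ge1$. Let $c=\ell^k$ with $k$ large. Let $a$ run over the classes mod $pc$ with $a\equiv t_0\pmod p$ and $a\equiv\varepsilon\pmod{\ell^{k_0}}$. Define $a^*$ mod $pc$ by $aa^*\equiv1\pmod c$ and $p\mid a^*$. Then
\[\gamma_a=\begin{pmatrix}a&(aa^*-1)/c\\c&a^*\end{pmatrix}\equiv\gamma_0\pmod p.\]
One of our powers $\varepsilon^n$ is congruent to $a$ mod $c$. So we may choose the representative $a^*$ to make $\tr\gamma_a=\varepsilon^n+\varepsilon^{-n}$. Then $\ZZ[\gamma_a]$ is an order of $F$ that is maximal at $p$. The period of $\gamma_a$ is
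\[\Omega(a/c+ic^{-3/2})-\Omega(-a^*/c+ic^{-1/2}).\]

Multiply this by $e(-n_0a/pc)$ and average over $a$. In the first term only frequencies congruent to $n_0$ mod $\ell^{k-k_0}$ survive. They give $b_{n_0}+O(c^{-1/4+2\epsilon})$. In the second term, detect the class of $a$ mod $\ell^{k_0}$ by additive characters. Each frequency then gives boundedly many Kloosterman sums mod $c$, whose first arguments have bounded greatest common divisor with $c$. So each frequency has average $O(c^{-1/2+\epsilon})$, and the second term contributes $O(c^{-1/4+2\epsilon})$. For large $k$, some $\gamma_a$ therefore has nonzero period.

Embed $F$ in $\mathrm M_2(\QQ)$ by this $\gamma_a$. Choose $g_\infty\in\SL_2(\RR)$ conjugating the diagonal torus to $(F\otimes\RR)^\times$. Integrate $t\mapsto\phi^\pm(tg_\infty)$ along the closed geodesics indexed by the narrow class group of $\ZZ[\gamma_a]$. The resulting function on that group is nonzero at the identity, and it is multiplied by $\pm1$ under $(-1,1)_\infty$. So $\phi^\pm$ has a nonzero toric period against a character $\psi'$ of this group of sign $\pm$. By Waldspurger's theorem \cite{Wa}, $L(f\otimes\Ind\psi',1)\ne0$.
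\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:bsd}]
Take $\psi'$ from Lemma~\ref{L:twist}, of sign opposite to that of $\psi$. By Tate's lifting theorem \cite[\S6]{Se77}, we can write $\psi/\psi'=\chi_2/\chi_2^c$. Here $\chi_2$ is a finite order Hecke character of $F$, unramified at $p$, and $\chi_2^c$ is its conjugate under $\Gal(F/\QQ)$. Put $\chi_1=\psi/\chi_2$. Each $\chi_i$ has different signs at the two real places, so $\Ind\chi_i$ comes from a cuspidal newform $g_i$ of weight one. The characters of the $g_i$ are inverse, and
\[\Ind\chi_1\otimes\Ind\chi_2=\varrho\oplus\Ind\psi'.\]
Hence $L(f\otimes g_1\otimes g_2,1)\ne0$.

Since $f\ne f\otimes\chi_F$, there are arbitrarily large primes $r$ inert in $F$ with $a_r(f)\ne0$. Take one that is unramified in $K_f$ and prime to the levels. All conjugates of $a_r(f)/r$ have absolute value less than one, so this number is not integral. Thus $a_r(f)$ is a unit for some embedding $\Qbar\hookrightarrow\Qbar_r$. Also $a_r(g_i)=0$, so Theorem~\ref{T:BSV} applies.

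The endomorphisms of $A_f$ are defined over a Galois field unramified outside $p$. That field meets $L$ in $\QQ$, so $\operatorname{End}_L(A_f)\otimes\QQ=K_f$. Let $x_1,\dots,x_n\in A_f(L)$ be a $K_f$-basis of $A_f(L)\otimes\QQ$. Then $(x_1,\dots,x_n)$ generates a Zariski dense subgroup of $A_f^n$. The $r$-adic analytic subgroup theorem \cite{FP} says that the logarithm of such a point lies in no hyperplane defined over $\Qbar$. So the logarithm attached to the differential of $f$ is injective on $A_f(L)\otimes_{K_f}\Qbar$.

If $\varrho$ occurred in this space, the Kummer map would therefore give a Selmer class for $f\otimes\varrho$ with nonzero restriction at $r$. This contradicts Theorem~\ref{T:BSV}.
\end{proof}

\subsection{Normalizers of Cartan subgroups}
We need one fact about conjugate curves. The argument is Elkies's \cite{El}.

\begin{lemma}\label{L:tree}
Let $E/K$ be non-CM with no $K$-rational isogeny of prime degree. If $s\in G_\QQ$ and $E^s$ is isogenous to $E$ over $\Qbar$, then $s(j_E)=j_E$.
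\end{lemma}
\begin{proof}
Such $s$ form a group $U\supseteq G_K$. For each prime $\ell$, it acts on the tree of curves isogenous to $E$, taken up to isogeny of degree prime to $\ell$. It fixes the centre of the finite orbit of $E$. If that centre were not $E$, then $G_K$ would fix the first edge from $E$ towards it, giving a rational $\ell$-isogeny. So $U$ fixes $E$ in every tree, and the cyclic isogeny $E\to E^s$ has degree one.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:cartan}]
Choose $L\supseteq K_0$ as above, and suppose there are counterexamples with $p\to\infty$. A model of $E$ over $\QQ(j_E)$ still has mod $p$ image of order prime to $p$. By Section~\ref{SS:not} we may therefore assume $K=\QQ(j_E)$. Let $P$ and $u$ be as in Section~\ref{S:geom}.

\smallskip\noindent\emph{Step 1: a measure on newforms.}
Let $\mathbf s=\operatorname{Tr}_{K/K_0}P\in J(K_0)\otimes\RR$. Since $K_0$ is not abelian, some $s\in[\Gamma,\Gamma]$ acts nontrivially on it. Then $\mathbf s-s\mathbf s$ is a signed sum of $2[K:K_0]$ distinct conjugates of $P$, and
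\[\|\mathbf s-s\mathbf s\|^2\ge(2-o(1))u.\]
If $K=K_0$, this follows from \eqref{E:mumford} and Proposition~\ref{P:height}. Otherwise it follows from Lemmas~\ref{L:tree} and~\ref{L:hecke}(ii).

The element $s$ acts trivially on one-dimensional representations. So for some $\varrho=\Ind\psi$, the $\varrho$-isotypic component $\mathbf v$ of $\mathbf s$ has $\|\mathbf v\|^2\gg u$. Passing to a subsequence, we may fix $\varrho$. Put
\[m_f=\|\mathbf v_f\|^2/\|\mathbf v\|^2,\qquad b(n)=\sum_fm_fa_n(f^+)=\ip{\mathbf v}{t_n\mathbf v}/\|\mathbf v\|^2.\]
Then $b(1)=\sum m_f=1$. Call a linear combination bounded if the sum of the absolute values of its coefficients is $O(1)$. The vector $\mathbf v$ is a bounded combination of conjugates of $P$. By Lemma~\ref{L:hecke}, the form $\sum b(n)e(nz)$ is a bounded combination of admissible forms, and $\sum_{f\ \mathrm{old}}m_f\ll1/p$.

\smallskip\noindent\emph{Step 2: central values.}
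Let $\mathfrak f$ be the conductor of $\varrho$, and let $L^*(\chi_F,s)$ omit the Euler factors at $p\mathfrak f$. For new $f$, the Rankin--Selberg function
\[L(f\otimes\varrho,s)=L^*(\chi_F,2s-1)\sum_na_n(f)a(n)n^{-s}\]
is entire, with conductor $(N\mathfrak f)^2$ and gamma factor $(2\pi)^{-2s}\Gamma(s)^2$. Its local root numbers are $1$ at $p$ and $\infty$, and $\chi_{F,q}(-1)$ at $q\mid\mathfrak f$. Their product is $+1$, because $F$ is real. Put
\[V(y)=\frac1{2\pi i}\int_{(2)}\Gamma(1+s)^2L^*(\chi_F,1+2s)\Bigl(\frac{4\pi^2y}{\mathfrak f}\Bigr)^{-s}\frac{ds}s,\qquad
S_f=\sum_n\frac{a_n(f^+)a(n)}nV\Bigl(\frac nN\Bigr).\]
Uniformly in $p$ we have $V(y)\ll(1+y)^{-10}$ and $V(y)=V_0+O(y^{1/4})$, where $V_0=L^*(\chi_F,1)\asymp1$.

For new $f$ the functional equation gives $2S_f=L(f\otimes\varrho,1)$. Hence $m_fS_f=0$, by Proposition~\ref{P:bsd}.

For old $f$ write $S_f$ as an integral over $\operatorname{Re}s=1/10$. The Euler factor at $p$ of the Dirichlet series is bounded there, and $L(f\otimes\varrho,s)$ has conductor $\asymp p^2$. The convexity bound gives $S_f\ll N^{1/10}p^{2/5+\epsilon}\ll p^{2/3}$. Altogether,
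\begin{equation}\label{E:zero}
\sum_fm_f|S_f|\ll p^{-1/3}.
\end{equation}

\smallskip\noindent\emph{Step 3: the mollified first moment.}
Fix $A'>A\ge2$, and define
\[M(f)=\prod_{q\le A}\Bigl(\sum_{k\ge0}a_{q^k}(f)a(q^k)q^{-k}\Bigr)^{-1}.\]
Each factor is a constant multiple of an inverse local $L$-factor, and so is a polynomial in $a_q(f)$. Thus $M(f)$ is the eigenvalue of a fixed combination of operators $T_k$, independent of $p$. It follows that $M(f)\ll_A1$, and that $\sum_fm_fM(f)f^+$ is a combination of admissible forms bounded in terms of $A$.

Expand $\sum_fm_fM(f)S_f$ as a sum over $n=n_1n_2$, where $n_1$ collects the prime factors up to $A$. By \eqref{E:tail}, the terms with $n_2>A'$ contribute $O_A(A'^{-1/4})+o(1)$. The other terms converge absolutely and uniformly in $f$ and $p$, by Deligne's bound. In them we may replace $V$ by $V_0$ at a cost of $o(1)$, and the sum over $n_1$ then cancels $M(f)$. So they contribute
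\[V_0\sum_{n_2\le A'}\frac{a(n_2)b(n_2)}{n_2}+o(1)=V_0\bigl(1+O(A^{-1/4})\bigr)+o(1).\]
Here we used \eqref{E:tail} again, since $n_2=1$ or $n_2>A$. Choose first $A$ and then $A'$ large. Then $|\sum_fm_fM(f)S_f|\gg1$ for large $p$, which contradicts \eqref{E:zero}.
\end{proof}

\subsection{Borel subgroups}
\begin{proposition}\label{P:borel}
Let $K\subseteq L$ have odd degree. For $p$ large in terms of $L$, no elliptic curve over $K$ has a $K$-rational $p$-isogeny.
\end{proposition}
\begin{proof}
Let $\lambda$ be the character of such an isogeny. The field $K$ contains no imaginary quadratic field. So for large $p$, \cite[Th.~1]{LV} says that $p\equiv3\pmod4$ and that $\lambda^{12}$ is the sixth power of the cyclotomic character. Let $\chi=(\frac\cdot p)$.

Let $3<q<p/4$ be inert in $F$ and unramified in $L$. Its Frobenius in $\Gamma$ is an involution and $[K:\QQ]$ is odd, so $K$ has a prime of norm $q$. Let $\lambda_q$ be the value of $\lambda$ on a Frobenius element at that prime.

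If the reduction there is potentially multiplicative, then $\lambda_q^{12}\in\{1,q^{12}\}$, so $q^6\equiv1\pmod p$. This happens for at most six $q$. Otherwise $\lambda_q+q/\lambda_q\equiv t\pmod p$ for an integer $t$ with $t^2\le4q$. Since $(\lambda_q^2/q)^6=1$, we have $t^2\equiv kq\pmod p$ with $k\in\{0,1,3,4\}$. As $4q<p$, this is an equality, and so $t=0$. Then $\lambda_q^2=-q$, and hence $\chi(q)=-1$.

It follows that the pairs $\{1,\chi(q)\}$ and $\{\chi_F(q),\chi_F\chi(q)\}$ agree for all primes $q<p/4$ outside a set $\Sigma$ of bounded size. (For split $q$ this is trivial.) So $1*\chi$ and $\chi_F*\chi_F\chi$ agree on all $n<p/4$ with no prime factor in $\Sigma$. The hyperbola method and the P\'olya--Vinogradov inequality give
\[\sum_{n\le y}(1*\chi)(n)=yL(\chi,1)+O(y^{1/2}p^{1/4}\log p),\qquad\sum_{n\le y}(\chi_F*\chi_F\chi)(n)\ll y^{1/2}p^{1/4}\log p.\]
Removing the primes in $\Sigma$ changes the main term and the errors by bounded factors. Taking $y=p/4$ gives $L(\chi,1)\ll p^{-1/4}\log p$. For large $p$ this contradicts Siegel's lower bound.
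\end{proof}

\subsection{The adelic representation}
\begin{proof}[Proof of Theorem~\ref{T:unif}]
The abelianization of $\Gamma$ is a $2$-group, so $K\cap\QQ^\cyc=\QQ$. Hence $\det\rho_{E,p}$ is surjective, and $\QQ(j_E)$ is real dihedral. Apply Theorem~\ref{T:cartan} to each of the finitely many subfields $K_0\ne\QQ$ of $K$. Together with Proposition~\ref{P:borel}, this shows that the image contains $\SL_2(\FF_p)$ for $p$ large in terms of $K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:crit}]
Take $C_K\ge19$ as in Theorem~\ref{T:unif}. Condition (G2) holds, so $\sqrt\Delta\in K^\cyc$ exactly when $\Delta\in\QQ^\times K^{\times2}$. As $[K:\QQ]$ is odd, this means that $\Delta\cdot N_{K/\QQ}(\Delta)$ is a square. Thus (ii) is equivalent to (G3), and both of our conditions are necessary.

Assume (i) and (ii). Surjectivity mod $5$ shows that $E$ is non-CM. Since $\Delta$ equals $j_E-1728$ up to squares, (ii) gives $j_E\notin\QQ$. By Theorem~\ref{T:unif}, $\rho_{E,\ell}$ is surjective for every $\ell\ge5$. Given (G2) and (G3), the lifting results of \cite[\S2.3]{Gr} show that surjectivity mod $4$, mod $9$ and mod every $\ell\ge5$ implies (G1). So $\rho_E$ is surjective.

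Finally, for $\ell\ge23$ the modular curves of the maximal subgroups of $\GL_2(\FF_\ell)$ with surjective determinant have genus at least two. By Faltings's theorem, only finitely many $j_E\in K$ fail (i) at some prime $23\le\ell\le C_K$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:general}]
The new condition is clearly necessary. Assume it, together with (G2), and take the bound to be at least $5$. Then $E$ is non-CM. For large $\ell$, Theorem~\ref{T:cartan} and the absence of isogenies show that $\rho_{E,\ell}$ is surjective. Then so is $\rho_{E,\ell^\infty}$, and (G1) holds.
\end{proof}

\subsection{A family of examples}
\begin{proof}[Proof of Theorem~\ref{T:example}]
We show that each condition of Theorem~\ref{T:crit} fails for only finitely many $n$. Let $\alpha_1,\alpha_2,\alpha_3\in L$ be distinct conjugates of $\alpha$, and discard any $n$ with $\alpha+n\in\{0,1728\}$.

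If (ii) fails, then $(n+\alpha_1-1728)/(n+\alpha_i-1728)$ is a square in $L$ for $i=2,3$. The two square roots define an irreducible cover of the $n$-line with four points above $\infty$. Siegel's theorem on integral points leaves finitely many $n$.

If (i) fails for $m$, the image lies in a maximal subgroup of $\GL_2(\ZZ/m\ZZ)$ with surjective determinant. This subgroup contains $-1$, since every character of $\GL_2(\hat\ZZ)$ kills $-1$ \cite[\S2.2]{Gr}. Its modular curve is a geometrically irreducible cover of the $j$-line over $\QQ$, of degree $D\ge2$, branched only over $0$, $1728$ and $\infty$. Pull it back along the three maps $n\mapsto n+\alpha_i$ and form the fibre product. Our integer $n$ lifts to an $L$-point of this product.

The three covers have disjoint finite branch loci, so the product is geometrically irreducible. Each cover has total ramification at least $D-1$ over the affine line. So the genus $g$ of the product satisfies
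\[2g-2\ge D^2(D-3)+R_\infty,\]
where $R_\infty$ is the ramification over $\infty$. If $D=2$, the cover is $y^2=j-1728$ up to twist, and $R_\infty=4$. In every case $g\ge1$, and Siegel's theorem applies again. Only finitely many subgroups occur, so the proof is complete.
\end{proof}

\end{document}
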